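\documentclass[a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{eg}{Example}
\newtheorem{rmk}{Remark}
\newtheorem{algo}{Algorithm}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\St}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Def}{Def}

\title{Sums of Finite Continued Fractions with Partial Quotients 1 and 2, and Hall's Theorem for Almost All Numerators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Hall, every real number is, modulo 1, a sum of two continued fractions with partial quotients at most 4. Following a problem of Kenyon, Bourgain asked whether every rational number in some interval is a sum of boundedly many \emph{rational} numbers with bounded partial quotients. We answer this question with the smallest possible bound, namely 2. Every rational number with denominator $q$ is an integer plus six finite continued fractions with partial quotients 1 and 2 and with denominators polynomial in $q$. On an open set of full measure, four summands are enough. We deduce this from an asymptotic formula for the number of fractions $b/q$ that are sums of two finite continued fractions over a given alphabet. The formula also shows that Hall's theorem, with two rational summands and the optimal bound 4, holds for all but $o(q)$ residues $b$ modulo $q$.
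\end{abstract}

\section{Introduction}

Continued fractions with bounded partial quotients form sets of measure zero, yet their sums are very large. In 1947, Hall \cite{Hal47} proved that every real number is an integer plus two continued fractions with partial quotients at most 4. Cusick \cite{Cus73} and Divi\v{s} \cite{Div73} showed that the partial quotients 1 and 2 suffice if four summands are allowed, and Hlavka \cite{Hla75} treated several mixed cases. Recently Algom, Rodriguez Hertz and Wang \cite{ARW26} proved that the convolution of two nonlinear self-conformal measures is absolutely continuous when their dimensions add up to more than 1. All these results concern infinite expansions. They give no reason for the summands to be rational when the target is rational.

In 2012, Bourgain \cite{Bou12} recorded Kenyon's problem of finding a theorem of Hall's type for the rational numbers, and formulated two versions of it. In the first, all summands must have the same denominator as the target. The second asks whether every rational number in a suitable interval is a sum of two, or at most $C$, rational numbers with partial quotients at most $C$. Bourgain proved that $b/q$ is a sum of fractions whose partial quotients add up to $O(\log q)$, which bounds neither the number of fractions nor the individual partial quotients. Lucas \cite{Luc04} had earlier given algorithms that search for bounded representations. Much more is known about the related conjecture of Zaremba. Bourgain and Kontorovich \cite{BK14} proved it for almost all denominators, and the preprints of Shkredov \cite{Shk26} and Zhang \cite{Zha26} give it for prime and for arbitrary denominators, with very large bounds. In Zaremba's problem, however, the numerator is ours to choose.

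We study the second version. The partial quotients 1 and 2 define a Cantor set of dimension $0.531\ldots$, barely above $\frac12$, so there is very little room. When digits are removed from both summands of $x+y=b/q$, the two tails remain related by a M\"obius map. This is the renormalization of Moreira and Yoccoz \cite{MY01}. As in Lagrange's theorem and in Raney's automata \cite{Ran73}, these maps have bounded size and bounded denominator, so only finitely many occur. If two different sequences of digits reach the same map, we can follow the first forwards and the second backwards, and we obtain a rational solution. Two difficulties remain. The sequences must survive for a time much longer than $\log q$, and they must meet in a way that creates no large partial quotient. For the first we iterate an entropy inequality, which is a form of the subcritical multislicing estimate of B\'enard and He \cite{BH24}. For the second we use large deviations.

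In Section \ref{sec2} we fix notation and collect some properties of random continued fractions. In Section \ref{sec3} we introduce a randomized algorithm that generates the digits of both summands. We show that its paths stay equidistributed and that they must merge. In Section \ref{sec4} we derive the main results. Theorem \ref{thm_count} counts the fractions $b/q$ that are sums of two finite continued fractions over any finite alphabet containing 1 and 2. Theorem \ref{thm_hall} gives Hall's bound 4 for almost all numerators. Theorem \ref{thm_six} represents every rational number with the partial quotients 1 and 2 alone. We conclude in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

Throughout, $\A$ is a finite set of positive integers containing 1 and 2. Let $\CC$ be the set of infinite continued fractions $[0;a_1,a_2,\dots]$ with all $a_i\in\A$, and let $\F$ be the set of finite ones. A finite expansion may end in 1. We write $\F(X)$ for the elements of $\F$ with denominator at most $X$, and we put $\EE=\CC+\CC$. Lebesgue measure is denoted by $|\cdot|$. Unless stated otherwise, implied constants and the positive constants $c,c',c''$ depend only on $\A$ and on the choices of $\alpha,N,\rho$ below.

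We use three classical facts. The Hausdorff dimension of $\CC$ exceeds $\frac12$ \cite{Goo41}. If $\A=\{1,2,3,4\}$, then $\EE=[\sqrt2-1,4\sqrt2-4]$ \cite{Hal47}. If $\A=\{1,2\}$, then $\EE+\EE+\Z=\R$ \cite{Cus73,Div73,Hla75}.

A word $w=a_1\cdots a_n$ acts by $w(z)=[0;a_1,\dots,a_n+z]$. We identify it with the corresponding integer matrix, so that concatenation is composition. Let $\bar w$ be the reversed word, $\iota(z)=-1/z$ and $\phi_b(z)=z/(1+bz)$. The usual formulae for convergents give $\bar w'(0)=w'(0)$ and
\begin{equation}\label{eq_words}
w^{-1}\iota=\iota\bar w,\qquad w(z)=w(0)+w'(0)\,\phi_{\bar w(0)}(z),\qquad w'(z)=\frac{w'(0)}{(1+\bar w(0)z)^2}.
\end{equation}

Fix $\alpha$ with $\frac12<\alpha<\dim\CC$, and a large even integer $N$. We call the elements of $\A^N$ \emph{letters}, and from now on words are strings of letters unless we speak of their digits. Give the letter $w$ a probability $p(w)$ proportional to $w'(0)^\alpha$, and extend $p$ multiplicatively to words. Then $p(\bar w)=p(w)$. The normalizing sum tends to infinity with $N$, so we may assume $p(w)\le(\min_{[0,1]}w')^\alpha$. We may also assume $w'\le e^{-2}$ on $[0,1]$. Let $\mu$ be the law of the point of $\CC$ whose letters are independent with law $p$. An interval $I$ meets only boundedly many intervals $u([0,1])$ of length comparable to $|I|$, so
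\begin{equation}\label{eq_frostman}
\mu(I)\ll|I|^\alpha .
\end{equation}
If $w$ is the first letter of $x\in\CC$, put $\lambda(x)=-\log w'(w^{-1}x)$. Thus $2\le\lambda\le\ell:=\max\lambda$.

The letters generate a strongly irreducible and proximal semigroup with positive Lyapunov exponent. The renewal theorem for products of random matrices therefore applies. In the affine coordinate it reads as follows.

\begin{lem}[\cite{Kes74}, {\cite[Section 4]{GLP16}}]\label{lem_renewal}
Let $u_j$ be a word of $j$ independent letters, and let $g$ be continuous with compact support on $[0,1]\times\R$. For $z\in[0,1]$,
$$\lim_{L\to\infty}\sum_{j\ge0}\E\,g\big(u_j(z),-\log u_j'(z)-L\big)=\frac1{\int\lambda\,d\mu}\iint g(x,\tau)\,d\mu(x)\,d\tau .$$
\end{lem}

The convergence is uniform in $z$, because $u$ and $\log u'$ are Lipschitz uniformly in $u$. The next lemma is a weak form of the spectral gap of Naud \cite{Nau05} and Li \cite{Li18}. Since $\alpha>\frac12$, it has a short direct proof.

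\begin{lem}\label{lem_anti}
Let $u_0$ be any word, $z\in[0,1]$, and $u$ a word of $j$ independent letters. Then $\PP\big(\log(u_0u)'(z)\in I\big)\ll|I|$ for every interval with $|I|\ge e^{-cj}$.
\end{lem}

\begin{proof}
By Esseen's concentration inequality, it suffices to show that the characteristic function is $O(|\kappa|^{-2})$ for $1\le|\kappa|\le e^{cj}$. Fix $k$ with $k(\alpha-\frac12)\ge2$. We may assume that $j$ is large. Write $u_0u=R_0P_1Q_1R_1\cdots P_kQ_kR_k$, where $R_0$ begins with $u_0$ and every block has $\gg j$ letters.

Apply the chain rule and \eqref{eq_words}. Up to an error $O(e^{-c'j})$, the quantity $\log(u_0u)'(z)$ is a sum of terms depending on single blocks and of the terms $-2\log(1+\bar w_1(0)w_2(0))$ for consecutive blocks $w_1,w_2$. Given all the $R_i$, the characteristic function is thus, up to $O(|\kappa|e^{-c'j})$, a product of $k$ factors
$$\E\big[a(P)\,b(Q)\,(1+XY)^{-2i\kappa}\big],\qquad X=\bar P(0),\quad Y=Q(0),\quad |a|=|b|=1.$$
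Take $c=c'/3$. Then $X$ and $Y$ are independent, and their laws satisfy \eqref{eq_frostman} for $|I|\ge1/|\kappa|$.

Put $g(x)=\E[b(Q)(1+xY)^{-2i\kappa}]$, and let $Y_1$ be an independent copy of $Y$. We bound $\sup|g|^2$ on each interval of length $\asymp1/|\kappa|$ by Sobolev's inequality, then expand the squares and integrate by parts in $x$. This gives
$$\E|g(X)|^2\ll|\kappa|^{1-\alpha}\int_0^1\big(|g|^2+|g'/\kappa|^2\big)\,dx\ll|\kappa|^{1-\alpha}\,\E\frac1{1+|\kappa||Y-Y_1|}\ll|\kappa|^{1-2\alpha}.$$
Each factor is therefore $O(|\kappa|^{1/2-\alpha})$, and the lemma follows.
\end{proof}

Fix a smooth probability density $\rho$ supported in $[-1,1]$. Put $\rho_\delta(x)=\delta^{-1}\rho(x/\delta)$ and $\psi_\delta=\rho_\delta-\rho_{\delta/2}$. The absolute continuity in the next proposition is a case of \cite[Theorem 1.1]{ARW26}. We need a version that is uniform over small pieces of $\CC$, and we obtain it by the same $L^1$ method.

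\begin{prop}\label{prop_ac}
The measure $\mu*\mu$ is absolutely continuous. If $\EE_+\subset\EE$ is the set where its density is positive, then
$$|\EE_+\cap[t-\Lambda,t+\Lambda]|\gg\Lambda\qquad(t\in\EE,\ 0<\Lambda\le2).$$
In particular, $|\EE|>0$ and $|\EE\setminus\EE_+|=0$.
\end{prop}

\begin{proof}
Let $X,Y$ be independent with law $\mu$. Let $u_0,v_0$ be words, possibly empty, with $u_0'(0)\asymp v_0'(0)\asymp\Lambda$, and let $\sigma$ be the law of $(u_0X+v_0Y)/\Lambda$. We claim that $\|\sigma*\psi_\delta\|_1\ll\delta^c$.

Write $\delta=e^{-n}\eta$, where $\eta=e^{-c'n}$ and $c'$ is small. Let $u,v$ be the shortest initial words of $X,Y$ whose derivatives at 0 are at most $e^{-n}$. Given $u$ and $v$, the variable $e^n(u_0X+v_0Y)/\Lambda$ is distributed as a translate of $a\phi_b(X)+a_1\phi_{b_1}(Y)$. Here $a=e^n(u_0u)'(0)/\Lambda\asymp1$ and $b=\overline{u_0u}(0)$, and $a_1,b_1$ are defined in the same way from $v_0v$.

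Fix $v$, and let $\Psi(a,b)$ be the $L^1$ norm of the convolution of this law with $\psi_\eta$. Then $\|\sigma*\psi_\delta\|_1\le\E\Psi$, and $\Psi$ is $O(1/\eta)$-Lipschitz. By \eqref{eq_frostman} we have $\int_{-T}^T|\widehat{\phi_b\mu}|^2\ll T^{1-\alpha}$. The Cauchy--Schwarz inequality and Plancherel's theorem give
$$\int_{a\asymp1}\Psi(a,b)^2\,da\ll\int|\hat\psi_1(\eta\kappa)|^2(1+|\kappa|)^{-\alpha}\,|\widehat{\phi_{b_1}\mu}(a_1\kappa)|^2\,d\kappa\ll\eta^{2\alpha-1}.$$

The number $j$ of letters of $u$ is $\asymp n$. Choose $J=\lfloor c''n\rfloor$ so that always $J\le j/2$. Fix a value of $j$, and condition on the letters of $X$ in positions $j-J+1,\dots,j$. If $c'$ is small enough, this determines $b$ up to $O(\eta^2)$. By Lemma \ref{lem_anti}, the conditional probability that $u$ has $j$ letters and $a$ lies in a given interval of length $\eta^2$ is $O(\eta^2)$. Summing over $j$, we get $\E\Psi\ll n(\eta^{\alpha-1/2}+\eta)$, which proves the claim.

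Summing over dyadic $\delta$ shows that $\sigma$ is absolutely continuous. It also gives a fixed $\delta$, independent of $u_0,v_0$, with $\|\sigma-\sigma*\rho_\delta\|_1\le\frac12$. Hence the density of $\sigma$ is positive on a set of measure $\gg1$.

Given $t=x+y\in\EE$, take for $u_0,v_0$ initial words of $x,y$ such that $u_0\CC+v_0\CC\subset[t-\Lambda,t+\Lambda]$. The law of $u_0X+v_0Y$ is absolutely continuous with respect to $\mu*\mu$, so the lower bound follows. The last assertion follows from Lebesgue's density theorem.
\end{proof}

\section{The Randomized Algorithm}\label{sec3}

Let $\St$ be the set of real M\"obius maps of determinant $-1$, with a Haar measure $ds$. Its elements are called \emph{states}. We put $\hat s=\iota s\iota$ and $g_t(z)=t-z$. A \emph{move} is a pair of words $\beta=(u,v)$, and it acts on states by
$$\beta\cdot s=u^{-1}sv.$$
This action preserves $ds$. The equation $u(x)+v(y)=t$ says that $x=(\beta\cdot g_t)(y)$.

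Two words \emph{form a fork} if their strings of digits are $w_1\,12\,w_3$ and $w_2\,21\,w_3$, in either order. Two moves $(u,v)$ and $(u_1,v_1)$ form a fork if $u,u_1$ do and $v,v_1$ do. A set of moves is \emph{fork-free} if no two of its elements form a fork.

\begin{lem}\label{lem_fork}
Suppose that $\beta=(u,v)$ and $\beta_1=(u_1,v_1)$ form a fork, and that $\beta\cdot g_t=\beta_1\cdot g_{t_1}$. Then $t=x+y$ with $x,y\in\F$. Moreover, $x$ has fewer digits than $uu_1$, and $y$ has fewer digits than $vv_1$.
\end{lem}

\begin{proof}
We have $g_tvv_1^{-1}=uu_1^{-1}g_{t_1}$. Evaluating at $\infty$ gives $t=x+y$ with $x=uu_1^{-1}(\infty)$ and $y=vv_1^{-1}(\infty)$. The maps $(12)(z)=\frac{2+z}{3+z}$ and $(21)(z)=\frac{1+z}{3+2z}$ satisfy
$$(12)\,\iota\,(12)=(21),\qquad(21)\,\iota\,(21)=(12).$$
If $u=w_1\,12\,w_3$ and $u_1=w_2\,21\,w_3$, then \eqref{eq_words} gives
$$x=w_1(12)(21)^{-1}w_2^{-1}\iota(0)=w_1(12)\,\iota\,(12)\bar w_2(0)=[0;w_1,2,1,\bar w_2].$$
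The other order, and the number $y$, are treated in the same way.
\end{proof}

\begin{eg}
Take $t=t_1=\frac{19}{17}$ and the strings of digits $\beta=(2212,21)$ and $\beta_1=(21,2212)$. The state $\beta\cdot g_t$ has trace zero, so it equals its inverse, which is $\beta_1\cdot g_t$. The construction gives
$$\frac{19}{17}=[0;2,2,2,1]+[0;1,2,2,2]=\frac7{17}+\frac{12}{17}.$$
\end{eg}

We next describe the states produced by random real summands. For a two-sided sequence $\omega$ of letters, let $x^+\in\CC$ have the letters $\omega_0,\omega_1,\dots$, and let $x^-\in\CC$ have the letters $\bar\omega_{-1},\bar\omega_{-2},\dots$. Put
$$\Omega=\{\xi=(\omega,\tau):0\le\tau<\lambda(x^+)\}.$$
The suspension flow $\Phi_n$, $n\in\R$, increases $\tau$ at unit speed. When $\tau$ reaches $\lambda(x^+)$, it shifts $\omega$ and resets $\tau$ to 0. It preserves the probability measure $\nu$ proportional to $p^{\Z}\times d\tau$. The letters passed in time $n\ge0$ form a word $u$ with $u'(0)\asymp e^{-n}$. With $a_\tau=\operatorname{diag}(e^{\tau/2},e^{-\tau/2})$, put
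$$E(\xi)=\begin{pmatrix}x^+&-1\\1&0\end{pmatrix}a_\tau\begin{pmatrix}1&U_\xi\\0&1\end{pmatrix},\qquad U_\xi=e^{-\tau}\phi_{x^+}(x^-).$$

Let $\zeta=(\xi,\xi')\in\Omega^2$ have law $\nu\times\nu$, and denote the coordinates of $\xi'$ by $y^\pm,\tau'$. The flow acts on both factors at once. Let $\beta_n(\zeta)$ be the pair of words passed in time $n$, and define
$$S(\zeta)=E(\xi)\operatorname{diag}(-1,1)E(\xi')^{-1},\qquad Z=(x^+,y^+,\tau,\tau'),\qquad U=U_\xi+U_{\xi'}.$$
Given $Z$, the points $x^-,y^-$ are independent with law $\mu$.

\begin{lem}\label{lem_flow}
Let $n\ge0$.
\begin{enumerate}
\item[(1)] $S(\zeta)$ is the unique state $s$ with $s(y^+)=x^+$, $\hat s(y^-)=x^-$ and $|s'(y^+)|=e^{\tau'-\tau}$.
\item[(2)] $S(\Phi_n\zeta)=\beta_n(\zeta)\cdot S(\zeta)$.
\item[(3)] $S$ is a function of $(Z,U)$. Both $\beta_n$ and $U\circ\Phi_n-e^{-n}U$ are functions of $Z$.
\item[(4)] If $x^-,y^-,\tau,\tau'$ are replaced by $0$, then $S$ becomes $g_{x^++y^+}$. Part (2) remains true, with $x^-=\bar u(0)$ and $y^-=\bar v(0)$ at time $n$, where $\beta_n=(u,v)$.
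\end{enumerate}
\end{lem}

\begin{proof}
The matrix $E(\xi)$ is characterized by having determinant 1, having first column $e^{\tau/2}(x^+,1)^T$, and sending 0 to $\iota(x^-)$. This gives (1). Together with \eqref{eq_words} it also gives $E(\Phi_n\xi)=u^{-1}E(\xi)a_n$, and hence (2). Conjugation by $a_n^{-1}$ multiplies $U_\xi$ by $e^{-n}$, and the two unipotent factors in $S$ combine into one with entry $U$. This gives (3). Part (4) is a direct substitution.
\end{proof}

To see that $S$ has a regular density, we use a variant of the transversality argument for projections \cite{Mar54,PS00}.

\begin{lem}\label{lem_marstrand}
Let $K\subset\St$ be compact. Let $\chi(x,y,s)$ be bounded and locally Lipschitz in $s$, uniformly in $x,y$, and put
$$F^\chi_\delta(s)=\iint\chi(x,y,s)\,\rho_\delta(sy-x)\,d\mu(x)\,d\mu(y).$$
Then $\|F^\chi_\delta\|_{L^2(K)}\ll1$ and $\|F^\chi_\delta-F^\chi_{\delta/2}\|_{L^2(K)}\ll\delta^{\alpha-1/2}$. Write $F^I_\delta$ when $\chi=1_I(y)$. If $I$ runs over intervals of length $\Lambda\ge\delta$ with bounded overlap, then $\sum_I\|F^I_\delta\|^2_{L^2(K)}\ll\Lambda^{2\alpha-1}$. The constants depend on $K$ and on the bounds for $\chi$.
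\end{lem}

\begin{proof}
Insert a smooth cutoff in $s$ and expand the squares, with variables $x,y,x_1,y_1$. Put $d=|x-x_1|+|y-y_1|+\delta$. States in a compact set are uniformly bi-Lipschitz on the projective line. So the integral over $s$ vanishes unless $d\asymp|x-x_1|+\delta\asymp|y-y_1|+\delta$. We claim that this integral is $O(1/d)$ for the kernel $\rho_\delta$, and $O(\delta/d^2)$ for the kernel $\psi_\delta$.

In a compact set, the states with $|sy-x|\le\delta$ have measure $O(\delta)$. This proves the claim when $d\ll\delta$. Otherwise, compose $s$ on the left with $z\mapsto x+\kappa(z-x)$, which preserves $ds$, and average over $\kappa\in[1,2]$ with a smooth weight. As a function of $\kappa$, the product of the weights and $\psi_\delta(\kappa(sy-x))$ has size and Lipschitz constant $O(1/\delta)$. The remaining factor is $\psi_\delta(\kappa(sy_1-x)+x-x_1)$. It has mean zero, $L^1$ norm $O(1/d)$, and support of length $O(\delta/d)$. The average is therefore $O(1/d^2)$. For $\rho_\delta$ it is $O(1/(\delta d))$. Integrating over the states with $|sy-x|\le\delta$ proves the claim.

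By \eqref{eq_frostman}, $\mu^4\{d\le\Lambda\}\ll\Lambda^{2\alpha}$. Since $1<2\alpha<2$, summing over dyadic values of $d$ gives all three bounds.
\end{proof}

Let $0<\varepsilon<\frac12$, and let $m$ be large in terms of $\varepsilon$. In what follows, sums over $\beta$ run over the $e^{O(m)}$ possible values of $\beta_m$. Let $\chi_\beta(x,y,\vartheta)$ be the measure of the set of $\tau$ for which $(x,y,\tau,\tau-\vartheta)$ is a value of $Z$ with $\beta_m=\beta$. The conditions on $\tau$ and on $\tau-\vartheta$ each define an interval. So $\chi_\beta$ is 1-Lipschitz in $\vartheta$, it vanishes for $|\vartheta|>\ell$, and $\sum_\beta\chi_\beta\le\ell$. Define
$$h^\delta_\beta(s)=\int\chi_\beta\big(x^+,y^+,-\log|s'(y^+)|\big)(1+x^+x^-)^2\rho_\delta(sy^+-x^+)\,\rho_\delta(\hat sy^--x^-)\,d\mu^4 .$$

For fixed $y^\pm$, use the Hopf coordinates $a=sy^+$, $b=\hat sy^-$, $\vartheta=-\log|s'(y^+)|$. In these coordinates Haar measure is a fixed multiple of $(1+ab)^{-2}\,da\,db\,d\vartheta$. By Lemma \ref{lem_flow}(1), we can normalize $ds$ so that, as $\delta\to0$, the measure $h^\delta_\beta\,ds$ tends weakly to the law of $S$ restricted to the event $\beta_m=\beta$.

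Expanding $(1+x^+x^-)^2$ writes $h^\delta_\beta$ as a sum of three products $F^\chi_\delta(s)F^{\chi'}_\delta(\hat s)$. By Lemma \ref{lem_marstrand}, the limit has a density $f_\beta$, and $\|h^\delta_\beta-f_\beta\|_1\ll\delta^{\alpha-1/2}$. Fix $\delta=e^{-C_0m}$, with a constant $C_0\ge2$ so large that the functions $h_\beta=h^\delta_\beta$ satisfy
\begin{equation}\label{eq_approx}
\sum_\beta\|h_\beta-f_\beta\|_1\le e^{-m}.
\end{equation}

Every point of the support of $h_\beta$ lies within $O(\delta)$ of some $S(\zeta)$ with $\beta_m(\zeta)=\beta$. The maps $s\mapsto\beta^{\pm1}\cdot s$ are linear on matrices, with norm $O(e^m)$. Hence all the functions $h_\beta$ and $h_\beta\circ\beta^{-1}$ are supported in one compact set independent of $m$, and they are $e^{O(m)}$-Lipschitz. Let $K$ be a fixed compact neighbourhood of this set and of the values of $S$. On $K$ define
\begin{align*}
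h(s)&=\sum_\beta h_\beta(s),& W(s)&=e^{-m}+\sum_\beta h_\beta(\beta^{-1}\cdot s),\\
B(s)&=\Big(\sum_I\Big(\sum_{\beta=(u,v),\ v(0)\in I}h_\beta(s)\Big)^2\Big)^{1/2},& M(s)&=\max_{\NN}\sum_{\beta\in\NN}h_\beta(\beta^{-1}\cdot s).
\end{align*}
Here $I$ runs over the intervals $[ie^{-\varepsilon m},(i+2)e^{-\varepsilon m}]$ with $i\in\Z$, and $\NN$ runs over the fork-free sets.

The space $\St$ is an open solid torus, and we identify it with an open subset of $\R^3$. Let $\D_r$ be its partition by the grid of cubes of side $e^{-r}$. Let $\eta$ be $e^{-2m}$ divided by the number of moves. Choose a constant $R\ge3$, independent of $\varepsilon$, such that each $h_\beta$ and each $h_\beta\circ\beta^{-1}$ varies by at most $\eta$ on sets of diameter $e^{-(R-2)m}$. The elements of $\D_{Rm}$ are called \emph{cells}, and we choose a point $s_D$ in each cell $D$. A cell is \emph{good} if it lies in $K$ and, at all of its points,
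\begin{equation}\label{eq_good}
h\ge W/2,\qquad B\le W/m,\qquad M\le e^{-c_1m}W .
\end{equation}
Otherwise it is \emph{bad}. The constant $c_1$ is fixed in Proposition \ref{prop_merge}.

\begin{algo}\label{alg}
Given a large integer $q$, put $n=\frac12\log q$. Choose $x^+,y^+$ independently with law $\mu$, and let $t$ be the point of $q^{-1}\Z$ nearest to $x^++y^+$. Let $\beta_n$ be the move determined by $Z=(x^+,y^+,0,0)$. Define
$$\begin{cases}
s_0=\beta_n\cdot g_t,\\
s_{j+1}=\beta\cdot s_j\ \text{ with probability }h_\beta(s_D)/h(s_D)&\text{if $s_j$ lies in the good cell $D$},\\
\text{stop}&\text{if $s_j$ lies in a bad cell}.
\end{cases}$$
\end{algo}

\begin{rmk}\label{rmk_finite}
By Lemma \ref{lem_flow}(4), $s_0$ lies within $O(e^n/q+e^{-n})=O(e^{-n})$ of $S(\Phi_n\zeta)$, for any $\zeta$ with $Z=(x^+,y^+,0,0)$. Also $s_{j+1}$ lies within $O(e^{-(R-1)m})$ of the support of $h_\beta\circ\beta^{-1}$. So all the states $s_j$ lie in $K$. Since $qs_j$ is an integer matrix, they belong to a set of $O(q^4)$ elements.
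\end{rmk}

\subsection{Merging}

We first show that only an exponentially small part of the moves arriving at a typical state can be fork-free. Put $T=\Phi_{-\ell}$. This map passes at least one letter in each factor. The $\sigma$-algebras generated by the $Z\circ T^i$ increase with $i$.

\begin{lem}\label{lem_ld}
Let $g$ be a bounded, almost everywhere continuous function on $\Omega^2$ with $\E g>0$. Then there is $c>0$, depending on $g$, such that $\PP\big(\sum_{i<n}g\circ T^i\le cn\big)\ll_g e^{-cn}$.
\end{lem}

\begin{proof}
Replace $g$ by a uniformly continuous minorant of positive mean that depends only on $Z$ and on finitely many past letters. Given $Z$, the past letters of $\xi$ and $\xi'$ are independent. Apply Lemma \ref{lem_renewal} to each factor, approximating the indicator of $0\le\tau<\lambda(x)$ from above and below. We find that $\E[g\circ T^L\mid Z]\to\E g$ uniformly.

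Choose $L$ so that this conditional expectation is at least $\frac12\E g$, and so that $g$ is a function of $Z\circ T^L$. Split the indices $i$ into residue classes modulo $2L$. In each class, every term has conditional expectation at least $\frac12\E g$ given the preceding terms. The Azuma--Hoeffding inequality completes the proof.
\end{proof}

\begin{prop}\label{prop_merge}
There is $c_1\in(0,\frac12)$ such that, for every measurable assignment $s\mapsto\NN(s)$ of fork-free sets,
$$\PP\big(\beta_m(\Phi_{-m}\zeta)\in\NN(S(\zeta))\big)\ll e^{-2c_1m}.$$
\end{prop}

\begin{proof}
Keep $Z$ and take a second, independent pair of pasts $x_1^-,y_1^-$, giving a value $U_1$. Then $U-U_1=e^{-\tau}A+e^{-\tau'}A'$, where
$$A=\phi_{x^+}(x^-)-\phi_{x^+}(x_1^-),\qquad A'=\phi_{y^+}(y^-)-\phi_{y^+}(y_1^-).$$
Integrating first over $\tau$ or $\tau'$, and using \eqref{eq_frostman} with $2\alpha>1$, we get
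$$\PP(|U-U_1|\le\delta)\ll\delta\,\E\big[\max(|A|,|A'|)^{-1}\big]\ll\delta\qquad(\delta>0).$$
Hence $U$ has a conditional density $G(\cdot\mid Z)$ with $\E\int G^2<\infty$. Since $U$ is bounded, $V=\log G(U\mid Z)$ satisfies $\E e^{|V|}<\infty$.

Let $d=\beta_\ell(T\zeta)$ be the most recent move. It takes finitely many values, and knowing $Z\circ T$ is the same as knowing $(Z,d)$. Given $Z$, a possible value $d=(u,v)$ has probability $p(d)=p(u)p(v)$. Let $\pi(\cdot)$ be the conditional law of $d$ given $(Z,U)$. By Lemma \ref{lem_flow}(3) and Bayes' formula,
\begin{equation}\label{eq_bayes}
\pi(d)=p(d)\,e^{\ell+V\circ T-V}.
\end{equation}

Put $\gamma=\max_\NN\pi(\NN)\le1$, with the maximum over fork-free sets. We claim that $\gamma<1$ with positive probability. Let $\mathcal X$ be the event that the two words of $d$ end in the digits 12 and 21 respectively. Let $\mathcal X_1$ be the event that they end in 21 and 12. If the first pair of pasts lies in $\mathcal X$ and the second in $\mathcal X_1$, then $x^-,y_1^-\in[\frac13,\frac25]$ and $x_1^-,y^-\in[\frac23,\frac34]$. So $-A/A'\in[\frac14,4]$. Since $\lambda\ge2>\log4$, integration over $\tau,\tau'$ shows that this happens together with $|U-U_1|\le\delta$ with probability $\gg\delta$. Letting $\delta\to0$, we see that the parts of $G$ contributed by $\mathcal X$ and by $\mathcal X_1$ have a positive inner product. A move in $\mathcal X$ and a move in $\mathcal X_1$ form a fork, so the claim follows.

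Take an increasing, generating sequence of finite partitions of the space of $(Z,U)$ into boxes with null boundaries. Let $\pi_k$ be the conditional law of $d$ given the $k$-th partition, and put
$$\tilde\pi=\frac{\pi_k+1/k}{\gamma_k},\qquad\gamma_k=\max_\NN\sum_{d'\in\NN}\big(\pi_k(d')+1/k\big).$$
Thus $\tilde\pi$ gives mass at most 1 to every fork-free set. By martingale convergence, $\E\log\pi_k(d)\to\E\log\pi(d)$ and $\E\log\gamma_k\to\E\log\gamma<0$. Fix $k$ such that $\E\log(\tilde\pi(d)/\pi(d))>0$.

The function $g=\log\big(\tilde\pi(d)/(p(d)e^\ell)\big)$ is bounded and almost everywhere continuous. By \eqref{eq_bayes} it has positive mean. Let $n=\lfloor m/\ell\rfloor$. By Lemma \ref{lem_ld} and the exponential moment of $V$,
\begin{equation}\label{eq_ratio}
\prod_{i<n}\frac{\pi(d)}{\tilde\pi(d)}\circ T^i=\exp\Big(V\circ T^n-V-\sum_{i<n}g\circ T^i\Big)\le e^{-cm}
\end{equation}
outside an event of probability $O(e^{-cm})$.

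Now fix $(Z,U)$, and hence $S$. The sequences $(d,d\circ T,\dots,d\circ T^{n-1})$ compatible with the event in the proposition form a rooted tree. A fork is preserved when we append one common move on the right and arbitrary moves on the left. So the continuations of each vertex form a fork-free set. Knowing $(Z,U)$ and a vertex of depth $i$ is the same as knowing $(Z,U)\circ T^i$. Therefore the conditional probability of a sequence is the product of its factors $\pi$, while the products of the factors $\tilde\pi$ add up to at most 1 over the tree. The sequences satisfying \eqref{eq_ratio} thus have total conditional probability at most $e^{-cm}$.
\end{proof}

Let $f=\sum_\beta f_\beta$ be the density of $S$.

\begin{lem}\label{lem_bad}
We have $\|W-f\|_{L^1(K)}\ll e^{-m}$. Moreover, the integral of $W$ over the bad cells is at most $e^{-c_2\varepsilon m}$, where $c_2>0$ does not depend on $\varepsilon$.
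\end{lem}

\begin{proof}
By Lemma \ref{lem_flow}(2) and the invariance of $\nu$, we also have $f=\sum f_\beta\circ\beta^{-1}$. So \eqref{eq_approx} gives $\|W-f\|_1+\|h-f\|_1\ll e^{-m}$. Proposition \ref{prop_merge}, applied to a set $\NN(s)$ attaining the maximum in $M(s)$, gives $\int M\ll e^{-2c_1m}$.

The inner sum in $B(s)$ is $O(F^{I'}_\delta(s)F^1_\delta(\hat s))$, where $I'$ is $I$ enlarged by $O(e^{-m})$. So $\int B\ll e^{-(\alpha-1/2)\varepsilon m}$, by Lemma \ref{lem_marstrand} and the Cauchy--Schwarz inequality.

The functions $h,W,B,M$ vary by $O(e^{-2m})$ on a cell, and $W\ge e^{-m}$. On a bad cell we therefore have $W\le3|W-h|+2mB+2e^{c_1m}M$ everywhere. Integrating proves the lemma.
\end{proof}

\subsection{Equidistribution}

Write $H$ for Shannon entropy. For a probability measure $\theta$ on the states of Algorithm \ref{alg} and for $r\ge Rm$, put
$$\Delta_r(\theta)=3r-H(\theta,\D_r)-\int\log W\,d\theta .$$
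Up to $O(1)$, this is the relative entropy on $\D_r$ of $\theta$ with respect to the probability measure proportional to $W\,ds$. The standard properties of relative entropy and Lemma \ref{lem_bad} give, for $Rm\le r\le r'$ and any set $A$,
\begin{gather}
-O(1)\le\Delta_r(\theta)\le\Delta_{r'}(\theta)+O(1)\le\Delta_r(\theta)+3(r'-r)+O(1),\label{eq_mono}\\
\theta(\text{bad cells})\le\frac{\Delta_{Rm}(\theta)+O(1)}{c_2\varepsilon m},\qquad\theta(A)\,\Delta_r\big(\theta(\cdot\mid A)\big)\le\Delta_r(\theta)+O(1).\label{eq_cond}
\end{gather}

\begin{lem}\label{lem_start}
There is $c_3\in(0,1)$, independent of $\varepsilon$, with the following property. Suppose that $m/n$ is fixed, and that $\theta$ is the law of $s_0$ conditioned on an event of probability at least $p_0>0$. Then $\Delta_r(\theta)=O(\log n)$ for $Rm\le r\le c_3n$. The implied constant depends on $m/n$ and $p_0$.
\end{lem}

\begin{proof}
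Choose $J=\lfloor cn\rfloor$ so that at least $2J$ letters are always passed in time $n$. Divide $\Omega$ into boxes by prescribing $\omega_{-J},\dots,\omega_J$ and an interval of length $\asymp e^{-c_3n}$ for $\tau/\lambda(x^+)$. If $c_3$ is small, $S$ varies by $O(e^{-c_3n})$ on a product of two boxes.

Let $\xi=(\omega,0)$ with $\omega$ random. If $j$ letters are passed in time $n$, the $\tau$-coordinate of $\Phi_n\xi$ is $\log(\omega_0\cdots\omega_{j-J-1})'(z)+b$, where $z$ and $b$ depend only on the letters from position $j-J$ on. Apply Lemma \ref{lem_anti} and sum over the $O(n)$ values of $j$. For small $c_3$, the probability that $\Phi_n\xi$ lies in a given box is $O(n)$ times the $\nu$-measure of that box.

By Remark \ref{rmk_finite} it follows that $\theta(D)\ll n^2\int_{D^*}f$ for $D\in\D_r$, where $D^*$ is $D$ dilated by a constant factor. The cubes with $\int_{D^*}f>2\int_{D^*}W$ have total $\theta$-mass $O(n^2\|f-W\|_1)=O(n^2e^{-m})$. On them, $\log\big(\theta(D)/\int_DW\big)\le O(n)$, because $W\ge e^{-m}$. On all other cubes this logarithm is at most $O(\log n)$.
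\end{proof}

A single move can turn equidistribution at scale $e^{-r}$ into equidistribution only at scale $e^{-r+m}$. The next lemma shows that, on average over three moves, the scale is almost as likely to improve as to worsen.

Identify $\mathfrak{sl}_2(\R)$ with the vector fields $X(z)\,\partial_z$, where $X$ is a polynomial of degree at most 2. For a bounded random $X\in\mathfrak{sl}_2(\R)\cong\R^3$ and an invertible linear map $L$, put $\Def(L)=\log|\det L|-H(\lfloor LX\rfloor)$. Counting volumes shows that
\begin{equation}\label{eq_def}
\Def(L)\le\Def(L_1)+O(1)\qquad\text{if }\|LL_1^{-1}\|\ll1 .
\end{equation}

\begin{lem}\label{lem_three}
Let $v_1,v_2,v_3$ be words with $v_i'(0)\asymp e^{-m}$, and suppose that the points $v_i(0)$ are at least $e^{-\varepsilon m}$ apart. Then, with an absolute constant $C_1$,
$$\sum_{i=1}^3\Def\big(e^r\Ad v_i^{-1}\big)\le\sum_{j=-1}^1\Def\big(e^{r+jm+C_1\varepsilon m}\big)+O(1).$$
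\end{lem}

\begin{proof}
First replace $v_i$ by the map $w_i(z)=i+e^{-m}z$. The coefficients of $\Ad(w_i^{-1})X$ are $e^mX(i)$, $X'(i)$ and $e^{-m}X''/2$. Write $[Y]_r=\lfloor e^rY\rfloor$ and $H_r=H([X]_r)$. By the chain rule for entropy, up to $O(1)$,
$$H\big([\Ad(w_i^{-1})X]_r\big)\ge H_{r-m}+H\big([(X(i),X'(i))]_r\mid[X]_{r-m}\big)+H\big([X(i)]_{r+m}\mid[X]_r\big).$$

The three values $X(i)$ determine $X$, so the last terms add up to at least $H_{r+m}-H_r-O(1)$. In the basis $(z-1)^2,(z-2)^2,(z-3)^2$, the pair $(X(i),X'(i))$ is linearly equivalent to the two coordinates other than the $i$-th. By Han's inequality, the middle terms add up to at least $2(H_r-H_{r-m})-O(1)$. The total is thus at least $H_{r-m}+H_r+H_{r+m}-O(1)$. This is the assertion for the $w_i$, with $C_1=0$.

In general, let $\gamma$ be the M\"obius map with $\gamma(v_i(0))=i$. Then $\|\Ad\gamma^{\pm1}\|\ll e^{O(\varepsilon m)}$. By \eqref{eq_words}, $v_i$ is the composition of $z\mapsto v_i(0)+e^{-m}z$ with a bounded map. So, up to a bounded factor, $v_i^{-1}\gamma^{-1}w_i$ is the map $z\mapsto e^m\gamma_i(e^{-m}z)$, where $\gamma_i(z)=\gamma^{-1}(i+z)-v_i(0)$. Since $\gamma_i$ fixes 0, this conjugation only shrinks its off-diagonal entry. Hence $\|\Ad(v_i^{-1}\gamma^{-1}w_i)\|\ll e^{O(\varepsilon m)}$.

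By \eqref{eq_def}, we may replace $e^r\Ad v_i^{-1}$ by $e^{r+O(\varepsilon m)}\Ad(w_i^{-1}\gamma)$. Apply the first case to $\Ad(\gamma)X$, and use \eqref{eq_def} once more to remove $\gamma$.
\end{proof}

\begin{prop}\label{prop_step}
Let $\theta$ be supported on good cells, and let $\theta'$ be its image under one step of Algorithm \ref{alg}. For $r\ge(R+2)m$,
$$\Delta_r(\theta')\le\frac13\sum_{j=-1}^1\Delta_{r+jm+C_1\varepsilon m}(\theta)+O(1+r/m^2).$$
\end{prop}

\begin{proof}
Let $s$ have law $\theta$, let $D$ be its cell, and let $\beta=(u,v)$ be the chosen move. Put $s'=\beta\cdot s$, and let $D'\in\D_r$ contain $s'$. The pair $(\beta,D')$ determines $D$ up to $O(1)$ choices, so
$$H(D')\ge H(D)+H(\beta\mid D)+H(D'\mid\beta,D)-H(\beta\mid D')-O(1).$$

Here $H(\beta\mid D)=\E\log\big(h(s_D)/h_\beta(s_D)\big)$. To bound $H(\beta\mid D')$, fix a point $s''$ in each $D'$, and give each move $\beta_1$ the weight $h_{\beta_1}(\beta_1^{-1}\cdot s'')+\eta$. These weights add up to at most $W(s'')\le2W(s')$. By the choice of $R$, the actual move has weight at least $h_\beta(s_D)$. Gibbs' inequality gives $H(\beta\mid D')\le\E\log\big(2W(s')/h_\beta(s_D)\big)$. Since $h(s_D)\gg W(s)$, we obtain
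\begin{equation}\label{eq_chain}
\Delta_r(\theta')\le3r-H(D'\mid\beta,D)-H(D)-\E\log W(s)+O(1).
\end{equation}

Condition on $D$. Then $\beta$ is independent of $X=\log(s_D^{-1}s)$, and
$$s'=(\beta\cdot s_D)\exp\big(\Ad(v^{-1})X\big),$$
where $\beta\cdot s_D\in K$ and $\Ad(v^{-1})X$ is small. So, up to $O(1)$, the quantity $3r-H(D'\mid\beta,D)$ is the average over $D$ and $\beta$ of $\Def(e^r\Ad v^{-1})$. Likewise $\Def(e^{r_1})=3r_1-H(\theta(\cdot\mid D),\D_{r_1})+O(1)$ for every $r_1\ge Rm$.

Draw three independent moves at $D$. They fail the separation hypothesis of Lemma \ref{lem_three} with probability at most $3B(s_D)^2/h(s_D)^2=O(m^{-2})$. In that case both sides of the lemma are still $O(r)$. Average the lemma over the three moves and over $D$, and insert the result in \eqref{eq_chain}. The proposition follows, since $H(D)+\E H(\theta(\cdot\mid D),\D_{r_1})\ge H(\theta,\D_{r_1})$.
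\end{proof}

\subsection{Finiteness}

We now compare the last two subsections with the finiteness of the set of states.

\begin{thm}\label{thm_main}
There is $C=C(\A)$ such that the number $t$ in Algorithm \ref{alg} belongs to $\F(q^C)+\F(q^C)$ with probability tending to $1$ as $q\to\infty$.
\end{thm}

\begin{proof}
Put $C_2=C_1+2$. Fix $\varepsilon<\frac12$ so small that $c_1c_3\ge20(C_2+1)\varepsilon$. Then fix a large integer $k$, and put
$$b_0=(C_2+1)\varepsilon k,\qquad m=\frac{c_3n}{b_0},\qquad A_j=\frac6\varepsilon\exp\big(\varepsilon(R+2-b_0)+C_2\varepsilon^2j\big).$$
Thus $c_1km\ge20n=10\log q$. Since $A_k=6\varepsilon^{-1}e^{\varepsilon(R+2)-\varepsilon^2k}$, we may assume that $b_0\ge R$ and $A_k\le c_2\varepsilon^3/4$.

The words used in $k$ steps of the algorithm have $O(\log q)$ digits in total. Choose $C$ so large that Lemma \ref{lem_fork}, applied to such words, produces elements of $\F(q^C)$. Suppose that, along a sequence of $q\to\infty$, the event $t\notin\F(q^C)+\F(q^C)$ has probability at least $p_0>0$. Let $\theta_0'$ be the law of $s_0$ given this event. Inductively, let $\theta_j$ be $\theta_j'$ conditioned on the good cells, and let $\theta_{j+1}'$ be the image of $\theta_j$ under one step.

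We claim that for $0\le j\le k$ and every fixed $b\ge R$,
\begin{equation}\label{eq_claim}
\limsup_q\frac{\Delta_{bm}(\theta_j')}m\le A_j\cosh\big(\varepsilon(b-R-2)\big).
\end{equation}
For $j=0$, Lemma \ref{lem_start} and \eqref{eq_mono} bound the left side by $3\max(b-b_0,0)\le3\varepsilon^{-1}e^{\varepsilon(b-b_0)}$, which is enough.

Assume \eqref{eq_claim} for $j$. Taking $b=R+2$, we see from \eqref{eq_mono} and \eqref{eq_cond} that the bad cells have $\theta_j'$-mass at most $\varepsilon^2/2$ for large $q$. So $\theta_j$ is defined, and by \eqref{eq_cond} it satisfies \eqref{eq_claim} with an extra factor $e^{\varepsilon^2}$. For real $x$,
$$\frac13\sum_{i=-1}^1\cosh\big(\varepsilon(x+i+C_1\varepsilon)\big)=\frac{1+2\cosh\varepsilon}3\cosh(\varepsilon x+C_1\varepsilon^2)\le e^{(C_1+1)\varepsilon^2}\cosh(\varepsilon x).$$
Proposition \ref{prop_step} now gives \eqref{eq_claim} for $j+1$ when $b\ge R+2$. For $R\le b<R+2$ it follows from \eqref{eq_mono}. This proves the claim. In particular $\theta_j\le2\theta_j'$ for all $j\le k$ and large $q$.

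Every atom of $\theta_j$ arises by a sequence of moves from some $g_t$ with $t\notin\F(q^C)+\F(q^C)$. By Lemma \ref{lem_fork}, for $j<k$ and every state $s$, the set
$$\NN=\{\beta:\theta_j(\beta^{-1}\cdot s)>0\}$$
is therefore fork-free. Put $a_j=\max_s\theta_j(s)/W(s)$, so that $a_0\le e^m$. If $s$ lies in a good cell, then \eqref{eq_good} gives
$$\theta_{j+1}(s)\ll a_j\sum_{\beta\in\NN}\big(h_\beta(\beta^{-1}\cdot s)+\eta\big)\le a_j\big(M(s)+e^{-2m}\big)\ll a_je^{-c_1m}W(s).$$
Hence $a_k\ll_ke^{m-c_1km}$.

We have $W\le e^{O(m)}$, with a constant independent of $k$. If $k$ was chosen large enough, every atom of $\theta_k$ thus has mass $O_k(e^{-c_1km/2})=O_k(q^{-5})$. But $\theta_k$ is a probability measure with $O(q^4)$ atoms, by Remark \ref{rmk_finite}. This is a contradiction.
\end{proof}

\section{Representation Results}\label{sec4}

Let $\mathcal B_q$ be the union of the intervals $[t-\frac1{2q},t+\frac1{2q}]$ over those $t\in q^{-1}\Z$ that do not lie in $\F(q^C)+\F(q^C)$. Theorem \ref{thm_main} says that $(\mu*\mu)(\mathcal B_q)\to0$. By Proposition \ref{prop_ac}, Lebesgue measure on $\EE$ is absolutely continuous with respect to $\mu*\mu$. Hence
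\begin{equation}\label{eq_lebesgue}
|\EE\cap\mathcal B_q|\to0\qquad(q\to\infty).
\end{equation}

\begin{thm}\label{thm_count}
Let $\A$ be a finite alphabet containing $1$ and $2$. Then $|\CC+\CC|>0$ and, as $q\to\infty$,
$$\#\{b\in\Z:\ b/q\in\F(q^C)+\F(q^C)\}=\big(|\CC+\CC|+o(1)\big)\,q .$$
The same formula holds with $\F$ in place of $\F(q^C)$.
\end{thm}

\begin{proof}
Positivity is part of Proposition \ref{prop_ac}, and the lower bound follows from \eqref{eq_lebesgue}. For the upper bound, note that $\F\cup\CC$ is compact, $\F$ is countable and $|\CC|=0$. So the closure of $\F+\F$ is a compact set of measure $|\EE|$. Such a set contains at most $(|\EE|+o(1))q$ points of $q^{-1}\Z$.
\end{proof}

\begin{thm}\label{thm_hall}
There is an absolute constant $C$ such that, for all but $o(q)$ residues $b$ modulo $q$, the fraction $b/q$ is an integer plus two finite continued fractions with partial quotients at most $4$ and denominators at most $q^C$. This becomes false if $4$ is replaced by $3$, even with no bound on the denominators.
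\end{thm}

\begin{proof}
For $\A=\{1,2,3,4\}$, the set $\EE$ is an interval of length greater than 1, so the first assertion follows from \eqref{eq_lebesgue}.

For $\A=\{1,2,3\}$ we have $\CC\subset[0.263,0.307]\cup[0.358,0.792]$, so $\EE+\Z$ misses $(0.614,0.621)$. The image in $\R/\Z$ of the closure of $\F+\F$ is thus a compact set of measure less than 1. A positive proportion of the residues therefore have no representation.
\end{proof}

\begin{thm}\label{thm_six}
Let $\A=\{1,2\}$.
\begin{enumerate}
\item[(1)] There is an open set $\mathcal O\subset\R$, with $\mathcal O+\Z$ of full measure, such that every rational number in $\mathcal O$ is a sum of four elements of $\F$.
\item[(2)] There is an absolute constant $C'$ such that every rational number with denominator $q$ is an integer plus a sum of six elements of $\F((2q)^{C'})$.
\end{enumerate}
\end{thm}

\begin{proof}
The function $t\mapsto|\EE\cap(t-\EE)|$ is continuous. Let $\mathcal O$ be the open set where it is positive, and let $K_1\subset\mathcal O$ be compact. By \eqref{eq_lebesgue} there is $Q_0$ with the following property: for $Q\ge Q_0$ and $t\in K_1\cap Q^{-1}\Z$, some real $z$ has both $z$ and $t-z$ outside $\mathcal B_Q$. The points of $Q^{-1}\Z$ nearest to $z$ and to $t-z$ add up to $t$, and each lies in $\F(Q^C)+\F(Q^C)$. So $t$ is a sum of four elements of $\F(Q^C)$. Every rational number lies in $Q^{-1}\Z$ for arbitrarily large $Q$, which gives the representation in (1).

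Let $t=t_1+t_2$ with $t_i\in\EE$, and put $E_i=\EE\cap[t_i-\Lambda,t_i+\Lambda]$. The function $1_{E_1}*1_{E_2}$ has integral $|E_1||E_2|$ and is at most $|E_2|$. By Proposition \ref{prop_ac},
$$|\mathcal O\cap[t-2\Lambda,t+2\Lambda]|\ge|E_1|\gg\Lambda.$$
By Lebesgue's density theorem, $\mathcal O$ has full measure in $\EE+\EE$. Since $\EE+\EE+\Z=\R$, this completes (1).

For (2), let $t\in[0,1]$. The set $t-\EE$ has positive measure, so it meets the open set $\mathcal O+\Z$. Every point of $\CC$ is a limit of points of $\F$. So there are $x,y\in\F$ and $j\in\Z$ with $t-x-y-j\in\mathcal O$, and the same $x,y,j$ work on a compact neighbourhood of $t$. Finitely many such neighbourhoods cover $[0,1]$.

Let $K_1\subset\mathcal O$ be the union of their translates. Let $Q_1\ge Q_0$ be a common multiple of the denominators of the finitely many $x,y$. If $t$ has denominator $q$, apply the first paragraph to $t-x-y-j$ with $Q=qQ_1$.
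\end{proof}

\begin{rmk}
Any interval in $\mathcal O$ answers Bourgain's question on boundedly many summands, with four summands and the bound 2. The bound cannot be 1, since then the sums of boundedly many terms have countable closure. In part (2) the partial quotients add up to $O(\log 2q)$. So the logarithmic total cost of \cite{Bou12} is attained with a bounded number of terms and with the digits 1 and 2 only.
\end{rmk}

\section{Conclusions}\label{sec5}

For every finite alphabet containing 1 and 2, we have shown that almost every fraction $b/q$ near the real sumset $\CC+\CC$ is a sum of two finite continued fractions of polynomial height. This gives Hall's theorem with its optimal bound for almost all numerators. It also gives a representation of every rational number by six finite continued fractions with partial quotients 1 and 2.

Several questions are left open. Our method starts from many numerators at once, so it does not show that the exceptional set in Theorem \ref{thm_hall} is empty. We do not know whether four summands suffice for every rational number in Theorem \ref{thm_six}, as they do for real numbers. We have not computed the exponent $C$. Finally, our summands have much larger denominators than the target, and the version of Kenyon's problem with a common denominator is not addressed here.

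\end{document}
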